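\documentclass[12pt]{amsart}
\usepackage{amssymb,enumerate}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Hs}{\mathcal{H}}
\newcommand{\hb}{\overline{h}}
\newcommand{\Xb}{\overline{X}}
\newcommand{\Yb}{\overline{Y}}
\newcommand{\eps}{\epsilon}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{propn}[thm]{Proposition}

\begin{document}

\title[Regularity under capacity constraints]{Regularity of Optimal Transportation with Capacity Constraints}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
When a transportation plan is required to lie below a given capacity, the optimal plan saturates the capacity on a set $W$ and vanishes elsewhere. We develop a regularity theory for the free boundary $\partial W$ and for the dual potentials, which were known only to be integrable. For a smooth non-degenerate cost between domains of dimension $d\ge3$, we show the potentials are unique and Lipschitz, and the free boundary has finite area. For smooth data the potentials are differentiable outside a set of Hausdorff dimension at most two, and the $(2d-1)$-dimensional free boundary has a tangent hyperplane outside a set of dimension at most $d+1+2/d$. No convexity or curvature hypothesis is needed. An appendix shows that Lipschitz regularity is optimal, that the dimension two is attained when $d=3$, and that continuity and uniqueness of the potentials fail when $d=2$.
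\end{abstract}

\maketitle

\section{Introduction}

Much is known about the smoothness of solutions to the Monge--Kantorovich problem \cite{C92} \cite{DF} \cite{V}, and about the free boundaries which appear when only part of the mass is moved \cite{CM}. A free boundary of another kind appears when the traffic between each source and each sink is limited. Its regularity is the subject of this paper.

Let $X,Y\subset\R^d$ be bounded domains carrying densities $f$ and $g$ of equal mass, and let $\hb$ be a {\it capacity} on $X\times Y$. Write $\Gamma(f,g)^{\hb}$ for the set of densities $0\le h\le\hb$ whose marginals are $f$ and $g$. Given a cost $c$, the problem is to find
\begin{equation}\label{primal}
\min_{h\in\Gamma(f,g)^{\hb}}\int_{X\times Y}c(x,y)h(x,y)\,dx\,dy .
\end{equation}
Korman and McCann \cite{KM} proved that for a non-degenerate cost the minimizer is unique and has the form $h=\hb1_W$. They asked how $W$ can be characterized, and what geometric and analytic properties its boundary has. Together with Seis \cite{KMS} they addressed the first question by producing {\it potentials}: functions $u\in L^1(X)$ and $v\in L^1(Y)$ such that, with $\Phi(x,y):=c(x,y)+u(x)+v(y)$,
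\begin{equation}\label{slack}
h=\hb\ \text{ a.e. on }\{\Phi<0\},\qquad h=0\ \text{ a.e. on }\{\Phi>0\}.
\end{equation}
The potentials are the optimizers of the dual linear program. We take up the second question, for which integrable potentials give no information.\\

\noindent{\bf Interpretation.} Think of $u(x)$ as the price of a good at $x$, and of $-v(y)$ as its price at $y$. Profitable routes run at full capacity and unprofitable ones are idle. The free boundary consists of routes which break even.\\

Three examples, verified in the appendix, limit what can be true. The cost $-x\cdot y$ used in them is equivalent to $\frac12|x-y|^2$.

\begin{ex}\label{ex:cone} (A conical potential.)
Let $d\ge3$, $X=\{|x|<1\}$, $Y=\{1<|y|<2\}$, $\hb=1$ and $c=-x\cdot y$. The set $W=\{x\cdot y>|x|/2\}$ is optimal for its own marginals, which are positive and real analytic. The potentials are $u=|x|/2$ and $v=0$.
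\end{ex}

\begin{ex}\label{ex:crease} (A crease.)
Let $d=3$ and $c=-x\cdot y$. There are smooth positive data on two spherical shells for which $\nabla u$ jumps across a two-dimensional sphere, and $\partial W$ has no tangent hyperplane along a set of dimension $4=d+1$.
\end{ex}

\begin{ex}\label{ex:plane} (Discontinuous potentials in the plane.)
Let $d=2$ and $c=-x\cdot y$. There are data satisfying all the other assumptions of section~\ref{sec:notation} which admit infinitely many essentially different pairs of potentials, some of them discontinuous.
\end{ex}

\noindent{\bf Motivation.} Without a capacity, $-u(x)$ is the minimum of $c(x,\cdot)+v$, so $u$ inherits a Lipschitz bound from the cost. With a capacity, $-u(x)$ is instead a {\it quantile} of $c(x,\cdot)+v$, at a level and for a measure which vary with $x$. A quantile changes quickly where the distribution has little mass, and this happens where $v$ is steep. One is led to an estimate $\mathrm{Lip}(u)\le C(1+\mathrm{Lip}(v))$, which does not close. Example~\ref{ex:plane} shows that the two potentials really can sustain each other's singularities. We shall see that three dimensions leave too much room for this to happen.\\

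\noindent{\bf Main result: Regularity.} Let $d\ge3$. The potentials are Lipschitz up to the boundary (Theorem~\ref{thm:lip}) and unique up to a constant (Theorem~\ref{thm:unique}). The set $W=\{\Phi<0\}$ is open, and its free boundary has finite $(2d-1)$-dimensional measure. If the data are smooth, the potentials are differentiable outside a set of Hausdorff dimension at most $2$, and have Taylor expansions of order $s>1$ outside a set of dimension at most $2s$ (Theorem~\ref{thm:taylor}). Outside a set of dimension at most $d+1+2/d$, the free boundary has a tangent hyperplane and lies in countably many $C^1$ hypersurfaces. At almost every one of its points it agrees with a smooth hypersurface to every order $s<d/2$ (Theorem~\ref{thm:fb}).\\

\noindent{\bf Strategy.} If $u$ is steep at $x$, then $v$ is steep along much of the set $\{\Phi(x,\cdot)=0\}$, and vice versa. For a largest jump this forces the cost to split as a function of $x$ plus a function of $y$ on a product of two $(d-1)$-dimensional sets, which non-degeneracy forbids. This gives continuity. To go further we regard the graphs of $u$ and $v$ as sets in $\R^{d+1}$, linked by the incidence relation $\Phi=0$. Averaging over this relation gains $d/2$ derivatives in $L^2$, however rough the potentials are. We deduce that steepness at a small scale either persists at a much larger scale, or spreads to a set of much larger volume. The second alternative can occur only boundedly often, and a Lipschitz bound results. The same gain of derivatives then controls the size of the singular sets.\\

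\noindent{\bf Main assumptions.} The cost is smooth and $\det D^2_{xy}c\ne0$; the data are Lipschitz and positive; and the problem stays feasible when the capacity is reduced slightly. The last condition is the one under which \cite{KMS} constructs potentials. We need no twist or curvature condition on the cost, and no convexity or smoothness of the domains.\\

\noindent{\bf Remark.} Other work on \eqref{primal} treats uniqueness, symmetries and explicit solutions \cite{KM13} \cite{P}, and a form of cyclical monotonicity \cite{Ch}. We know of no earlier regularity theorem for its free boundary. The recent theory for transport with an entropic or power penalty \cite{CKX} \cite{GN} \cite{GK} concerns strictly convex penalties, for which the potentials are convex when $c=-x\cdot y$; it does not cover a hard constraint.

Several of our tools are borrowed. Lemma~\ref{lem:osc} is H\"ormander's estimate \cite{H}, written for measures. The use of $L^2$ smoothing for Radon transforms \cite{PS} to control incidences, unions of hypersurfaces and exceptional sets is familiar from \cite{F} \cite{EIT} \cite{ILT}. Proposition~\ref{prop:count} follows the counting argument of multifractal analysis \cite{J}, and the use of secant directions in Proposition~\ref{prop:cont} is in the spirit of \cite{MPW}.\\

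\noindent{\bf Remark.} Our differentiability statements are pointwise: we do not prove that the singular sets are closed. Nor do we know whether $d+1+2/d$ can be lowered to $d+1$, the value attained in Example~\ref{ex:crease}.

\section{Notation, conventions, and assumptions}\label{sec:notation}

Except in Example~\ref{ex:plane}, we take $d\ge3$. The sets $X,Y\subset\R^d$ are bounded, open and connected, with Lebesgue negligible boundaries. We write $|E|$ for Lebesgue measure, $\Hs^k$ for Hausdorff measure and $\dim$ for Hausdorff dimension. The letters $C$ and $\kappa$ denote large and small positive constants. They may change from line to line and depend on the data and the potentials, but not on the scales $\eps,\delta,r$.

\subsection{Assumptions on the cost}
\begin{itemize}
\item[(C1)] $c$ is $C^\infty$ on a neighbourhood of $\Xb\times\Yb$;
\item[(C2)] $\det D^2_{xy}c\neq0$ on $\Xb\times\Yb$.
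\end{itemize}
After a cut-off we may suppose $c\in C_c^\infty(\R^{2d})$. Fix bounded open sets $X^+\supset\Xb$ and $Y^+\supset\Yb$ such that (C2) persists on the closure of $X^+\times Y^+$. By compactness there is $r_0>0$ such that
\begin{equation}\label{loc}
|\nabla_yc(x,y)-\nabla_yc(x',y)|\ge\kappa|x-x'|
\end{equation}
whenever $x,x'\in\Xb$, $|x-x'|\le r_0$, and $y$ lies in a fixed neighbourhood of the closure of $Y^+$.

\subsection{Assumptions on the marginals and the capacity}
\begin{itemize}
\item[(H1)] $f$, $g$ and $\hb$ are Lipschitz and strictly positive on $\Xb$, $\Yb$ and $\Xb\times\Yb$;
\item[(H2)] $\Gamma(f,g)^{\hb/\eta}\ne\emptyset$ for some $\eta>1$.
\end{itemize}
These four assumptions are in force throughout. We say the {\it data are smooth} if $f,g,\hb$ are moreover restrictions of $C^\infty$ functions. All the assumptions are symmetric in $X$ and $Y$, so every statement below has a mirror image, which we use freely.

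\subsection{Potentials}
The following is the main theorem of \cite{KMS} and its corollary, after a normalization of volumes and masses.

\begin{thm}\label{thm:KMS} (Korman--McCann--Seis)
Let $f,g,\hb$ be continuous and strictly positive on $\Xb$, $\Yb$, $\Xb\times\Yb$, let $c$ be integrable, and assume (H2). Then $h\in\Gamma(f,g)^{\hb}$ solves \eqref{primal} if and only if \eqref{slack} holds for some $(u,v)\in L^1(X)\times L^1(Y)$.
\end{thm}

Fix the minimizer $h$ and any pair $(u,v)$ satisfying \eqref{slack}. For $p=(x,a)$ and $q=(y,b)$ in $\R^d\times\R$ put
\[
[p,q]:=c(x,y)+a+b,
\]
and let $\Lambda\ge1$ be a Lipschitz constant for this function in each of $p$ and $q$. Points on the graphs of the potentials are written $\tilde x:=(x,u(x))$ and $\tilde y:=(y,v(y))$. We set $\Phi_p(y):=[p,\tilde y]$ and $\Phi_q(x):=[\tilde x,q]$. Sets such as $\{\Phi_p<0\}$ are understood to be subsets of $Y$.

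\section{Potentials are continuous}

For $p=(x,a)\in\Xb\times\R$ define
\[
F^-(p):=\int_{\{\Phi_p<0\}}\hb(x,y)\,dy,\qquad F^+(p):=\int_{\{\Phi_p\le0\}}\hb(x,y)\,dy,
\]
and let $G_X$ be the set of $p$ for which $F^-(p)\le f(x)\le F^+(p)$.

\begin{lem}\label{lem:quantile}
The set $G_X$ is compact and contains $\tilde x$ for almost every $x\in X$. Moreover:
\begin{enumerate}[(a)]
\item there is $m>0$ such that $|\{\Phi_p\le0\}|\ge m$ and $|\{\Phi_p\ge0\}|\ge m$ for all $p\in G_X$;
\item if $p=(x,a)$ and $p'=(x',a')$ lie in $G_X$ and $a'-a>\Lambda|x-x'|$, then $|\{\Phi_p<0<\Phi_{p'}\}|\le C|x-x'|$.
\end{enumerate}
\end{lem}

\begin{proof}
By Fatou's lemma $F^-$ is lower and $F^+$ is upper semicontinuous, so $G_X$ is closed. It contains almost every $\tilde x$ by \eqref{slack} and Fubini's theorem. From (H2) we have $\int_Y\hb(x,y)\,dy\ge\eta f(x)$ on $\Xb$. Hence for $p\in G_X$ the integrals of $\hb(x,\cdot)$ over $\{\Phi_p\le0\}$ and $\{\Phi_p\ge0\}$ are at least $f(x)$ and $(\eta-1)f(x)$. This gives (a). Since $v$ is finite almost everywhere, (a) shows that $G_X$ is bounded.

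In (b) we have $\Phi_{p'}>\Phi_p$, so $\{\Phi_{p'}\le0\}\subset\{\Phi_p<0\}$. The integral of $\hb(x,\cdot)$ over the difference of these sets is at most
\[
F^-(p)-F^+(p')+C|x-x'|\le f(x)-f(x')+C|x-x'|\le C|x-x'|.\qedhere
\]
\end{proof}

\begin{lem}\label{lem:sep}
If two relatively closed sets $A,B\subset Y$ of positive measure cover $Y$, then $\Hs^{d-1}(A\cap B)>0$.
\end{lem}

\begin{proof}
A relatively closed $\Hs^{d-1}$-null set does not disconnect $Y$: its projections onto hyperplanes are null, so almost every small translate of a polygonal path misses it. But if $A\cap B$ were null, $A\setminus B$ and $B\setminus A$ would be non-empty open sets partitioning its complement.
\end{proof}

\begin{propn}\label{prop:cont}
The potentials have representatives which are continuous on $\Xb$ and $\Yb$, and whose graphs lie in $G_X$ and $G_Y$.
\end{propn}

\begin{proof}
Let $K_X\subset G_X$ be the support of the push forward of Lebesgue measure on $X$ by $x\mapsto\tilde x$. It is compact and projects onto $\Xb$. Let $u_-(x)\le u_+(x)$ be the extreme values in its fibre over $x$. Then $u_-$ is lower semicontinuous, $u_+$ is upper semicontinuous, and $u_-\le u\le u_+$ almost everywhere. Define $K_Y$ and $v_\pm$ likewise, and let $J$ be the largest value taken by $u_+-u_-$ or $v_+-v_-$. It suffices to show $J=0$, so suppose $J>0$.

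Put $\Sigma_X:=\{u_+-u_-=J\}$ and $\Sigma_Y:=\{v_+-v_-=J\}$. At least one of these sets is non-empty. The functions $u_\pm$ are continuous on $\Sigma_X$ and $v_\pm$ on $\Sigma_Y$. Therefore
\[
\Psi(x,y):=c(x,y)+u_+(x)+v_-(y)=c(x,y)+u_-(x)+v_+(y)
\]
is continuous on $\Sigma_X\times\Sigma_Y$.

Let $x\in\Sigma_X$. Lemma~\ref{lem:quantile}(b) with $x'=x$ shows $c(x,y)+u_+(x)+v(y)\notin(0,J)$ for almost every $y$. By the definition of support,
\begin{equation}\label{gap}
c(x,y)+u_+(x)+b\notin(0,J)\qquad\text{for all }(y,b)\in K_Y .
\end{equation}
Taking $b=v_\pm(y)$, we find that either $\Psi=0$ or $|\Psi|\ge J$ at each point. So $\{\Psi=0\}$ is relatively open in $\Sigma_X\times\Sigma_Y$.

Next, \eqref{gap} shows that the relatively closed sets
\[
A:=\{c(x,\cdot)+u_+(x)+v_-\le0\},\qquad B:=\{c(x,\cdot)+u_+(x)+v_+\ge J\}
\]
cover $Y$. Both have positive measure, by Lemma~\ref{lem:quantile}(a) at the points $(x,u_\pm(x))$. On $A\cap B$ we have $v_+-v_-\ge J$, so $A\cap B\subset\Sigma_Y$ and $\Psi(x,\cdot)=0$ there. Call a point of $\Sigma_Y$ {\it fat} if each of its neighbourhoods meets $\Sigma_Y$ in a set of positive $\Hs^{d-1}$ measure. By Lemma~\ref{lem:sep}, every $x\in\Sigma_X$ has a fat $y$ with $\Psi(x,y)=0$. Using this and its mirror image in turn, we find fat points $x_0\in\Sigma_X$ and $y_0\in\Sigma_Y$ with $\Psi(x_0,y_0)=0$.

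Since $\Psi$ vanishes near $(x_0,y_0)$,
\[
c(x,y)-c(x',y)-c(x,y')+c(x',y')=0
\]
for $x,x'\in\Sigma_X$ near $x_0$ and $y,y'\in\Sigma_Y$ near $y_0$. Let $V_X$ be the span of all limits of $(x-x')/|x-x'|$ as distinct points $x,x'\in\Sigma_X$ tend to $x_0$, and define $V_Y$ likewise. The identity implies that the bilinear form $D^2_{xy}c(x_0,y_0)$ vanishes on $V_X\times V_Y$. By (C2), $\dim V_X+\dim V_Y\le d$. On the other hand, orthogonal projection onto $V_X$ is bi-Lipschitz on $\Sigma_X$ near $x_0$, since otherwise some limit direction would lie outside $V_X$. As $x_0$ is fat, $\dim V_X\ge d-1$; similarly $\dim V_Y\ge d-1$. This contradicts $d\ge3$.
\end{proof}

From now on $u$ and $v$ denote these representatives.

\section{An oscillatory integral estimate}

The next lemma is insensitive to the potentials, which will enter it only through factors of modulus one.

\begin{lem}\label{lem:osc}
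Let $A\in C^\infty(\R^{2d})$. For every $\lambda\in\R$ and every finite complex measure $\nu$ on $\Xb$,
\[
\int_{Y^+}\Big|\int e^{i\lambda c(x,y)}A(x,y)\,d\nu(x)\Big|^2dy\le C_A\iint\frac{d|\nu|(x)\,d|\nu|(x')}{(1+|\lambda||x-x'|)^{d+1}} .
\]
If $d\nu=\phi\,dx$, the right side is at most $C_A(1+|\lambda|)^{-d}\|\phi\|_{L^2(X)}^2$.
\end{lem}

\begin{proof}
Splitting $\nu$ into boundedly many pieces, we may assume its support has diameter at most $r_0$. Replace $1_{Y^+}$ by a larger smooth cut-off supported where \eqref{loc} holds, and expand the square. The resulting integral in $y$ has phase $\lambda|x-x'|S(y)$, where $S:=(c(x,\cdot)-c(x',\cdot))/|x-x'|$. All derivatives of $S$ are bounded uniformly in $x,x'$, and $|\nabla S|\ge\kappa$ by \eqref{loc}. Integrating by parts $d+1$ times gives the first claim. The second follows from Schur's test.
\end{proof}

Let $k(t):=\max(1-|t|,0)$ and $k_\eps(t):=\eps^{-1}k(t/\eps)$. We shall use the elementary inequalities
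\begin{equation}\label{tent}
1_{[-\eps,\eps]}\le4\eps k_{2\eps},\qquad k_\eps(t')\le4k_{2\eps}(t)\ \text{ if }|t-t'|\le\eps .
\end{equation}
For a finite positive measure $\mu$ on $\Xb\times\R$ define
\[
M_\eps\mu(q):=\int k_\eps([p,q])\,d\mu(p).
\]

\begin{lem}\label{lem:avg}
Let $0<\eps\le\delta\le1$.
\begin{enumerate}[(a)]
\item If $\mu$ is Lebesgue measure on a bounded Borel set $T\subset\Xb\times\R$, then
\[
\|M_\delta\mu-M_\eps\mu\|^2_{L^2(Y\times\R)}\le C\delta^3|T|.
\]
\item Let $\mu$ be a probability measure whose marginal $\sigma$ on $\Xb$ satisfies
\begin{equation}\label{energy}
\sigma\otimes\sigma\,\{|x-x'|\le r\}\le C_0r^\alpha\qquad\text{for all }r>0 .
\end{equation}
Write $\|\cdot\|$ for the $L^2(Y)$ norm of a function evaluated at $\tilde y$. If $\alpha=2$, then $\|M_\eps\mu\|\le C\log(2/\eps)$. If $\alpha=5/2$, then $\|M_\eps\mu\|\le C$ and $\|M_\delta\mu-M_\eps\mu\|\le C\delta^{1/4}$. Here $C$ depends on $\mu$ only through $C_0$.
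\end{enumerate}
\end{lem}

\begin{proof}
The Fourier transform $\widehat k(\lambda)=4\lambda^{-2}\sin^2(\lambda/2)$ is integrable, so
\[
M_\eps\mu(y,b)=\frac1{2\pi}\int\widehat k(\eps\lambda)e^{i\lambda b}I_\lambda(y)\,d\lambda,\qquad I_\lambda(y):=\int e^{i\lambda(c(x,y)+a)}d\mu(x,a).
\]
Note that $|\widehat k(\eps\lambda)|\le C\min(1,(\eps\lambda)^{-2})$ and $|\widehat k(\delta\lambda)-\widehat k(\eps\lambda)|\le C\min(1,(\delta\lambda)^2)$.

(a) Let $\phi_\lambda(x):=\int e^{i\lambda a}1_T(x,a)\,da$. Lemma~\ref{lem:osc} and $d\ge3$ give $\|I_\lambda\|^2_{L^2(Y)}\le C|\lambda|^{-3}\|\phi_\lambda\|_{L^2(X)}^2$. Since $\min(1,(\delta\lambda)^4)|\lambda|^{-3}\le\delta^3$, the claim follows from Plancherel's theorem in $b$ and in $a$.

(b) The projection of $e^{i\lambda a}\mu$ to $\Xb$ has variation at most $\sigma$. Lemma~\ref{lem:osc} and a dyadic decomposition in $|x-x'|$ give $\|I_\lambda\|_{L^2(Y)}\le C(1+|\lambda|)^{-\alpha/2}$. Now set $b=v(y)$ and apply Minkowski's inequality to the integral in $\lambda$.
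\end{proof}

\section{Thinness is inherited across the free boundary}\label{sec:thin}

For $\eps>0$ let $\ell(\eps)$ be the smallest of the following numbers: $\eps/(8\Lambda)$; the distances $|x-x'|$ with $|u(x)-u(x')|\ge\eps$; and the distances $|y-y'|$ with $|v(y)-v(y')|\ge\eps$. By Proposition~\ref{prop:cont} the minimum is attained and positive. The function $\ell$ is non-decreasing. Put
\[
\theta(\eps):=\ell(\eps)/\eps\in(0,1].
\]
The potentials are Lipschitz if $\theta$ is bounded below as $\eps\to0$. We decrease $m$, if necessary, so that Lemma~\ref{lem:quantile}(a) holds for both $G_X$ and $G_Y$.

\begin{defn}
A point $p\in\Xb\times\R$ is $(\eps,\tau)$-thin if
\[
|\{|\Phi_p|\le\eps\}|\le\tau,\qquad|\{\Phi_p<-\eps\}|\ge m,\qquad|\{\Phi_p>\eps\}|\ge m .
\]
Thin points of $\Yb\times\R$ are defined symmetrically.
\end{defn}

Thinness is preserved when $\eps$ decreases or $\tau$ increases. If $p$ is $(\eps,\tau)$-thin, every point of $\Xb\times\R$ within $\eps/(2\Lambda)$ of $p$ is $(\eps/2,\tau)$-thin. Since the potentials are bounded, all thin points lie in one bounded set.

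\begin{lem}\label{lem:steep}
If $u(x')-u(x)\ge\eps$ and $|x-x'|\le\eps/(8\Lambda)$, then $p:=(x,u(x)+\eps/2)$ is $(\eps/4,C|x-x'|)$-thin.
\end{lem}

\begin{proof}
We have $\Phi_{\tilde x}=\Phi_p-\eps/2$ and $\Phi_{\tilde x'}\ge\Phi_p+3\eps/8$. Hence
\begin{gather*}
\{|\Phi_p|\le\eps/4\}\subset\{\Phi_{\tilde x}<0<\Phi_{\tilde x'}\},\\
\{\Phi_{\tilde x'}\le0\}\subset\{\Phi_p<-\eps/4\},\qquad\{\Phi_{\tilde x}\ge0\}\subset\{\Phi_p>\eps/4\},
\end{gather*}
and Lemma~\ref{lem:quantile} applies.
\end{proof}

To sample the zero set of $\Phi_p$ we cross it along random paths.

\begin{lem}\label{lem:paths}
There are $\varrho\in(0,1]$, $L\ge1$ and $C$ with the following property. Any two Borel sets $A,B\subset Y$ of measure at least $m$ are joined by a random $1$-Lipschitz path $\gamma:[0,L]\to Y$, staying at distance at least $\varrho$ from $\partial Y$, such that for all Borel sets $E$ and all balls $B_r$ of radius $r$,
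\begin{equation}\label{path}
\mathbb E\,|\{t:\gamma(t)\in E\}|\le C|E|,\qquad\Prob(\gamma\text{ meets }B_r)\le Cr^{d-1}.
\end{equation}
\end{lem}

\begin{proof}
Choose a connected open set $Y'$ with $|Y\setminus Y'|\le m/2$, at distance at least $2\varrho$ from $\partial Y$ for some $\varrho\in(0,1]$. Cover it by finitely many balls $B_\varrho(z_i)$ with $z_i\in Y'$, and join each pair of centres by a polygonal path $\gamma_{ij}:[0,1]\to Y'$. Take the first $i$ maximizing $|A\cap B_\varrho(z_i)|$ and the first $j$ maximizing $|B\cap B_\varrho(z_j)|$; both measures are at least $\kappa$. Let $z_i+w_0$ and $z_j+w_1$ be independent uniform points of these two sets, and put
\[
\gamma(t):=\gamma_{ij}(t)+(1-t)w_0+tw_1 .
\]
Since $\max(t,1-t)\ge\frac12$, the law of each $\gamma(t)$ has density at most $C$. Rescaling time gives a $1$-Lipschitz path and the first estimate. The second follows from it, since a path meeting $B_r$, with $r\le\frac12$, spends time at least $r$ in the doubled ball.
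\end{proof}

We use the same $\varrho$ and $L$ for $X$ and for $Y$. Suppose $\Phi_p(\gamma(t_0))=0$ and $\delta\le1$. By the definition of $\ell$,
\begin{equation}\label{stay}
|v(\gamma(t))-v(\gamma(t_0))|<\delta\ \text{ and }\ |\Phi_p(\gamma(t))|\le2\delta\qquad\text{if }|t-t_0|<\ell(\delta).
\end{equation}
Every path from $\{\Phi_p\le0\}$ to $\{\Phi_p\ge0\}$ has such a time $t_0$. So \eqref{path} yields
\begin{equation}\label{lower}
|\{|\Phi_p|\le2\delta\}|\ge\kappa\,\ell(\delta)\qquad\text{if $p$ is thin or $p\in G_X$.}
\end{equation}

\begin{lem}\label{lem:prop}
There is $C_1$ such that the following holds whenever $p$ is $(\eps,\tau)$-thin and $0<C_1\tau\le\eps$. There are a random path $\gamma$ as in Lemma~\ref{lem:paths} and a random point $z=\gamma(t_0)$ such that $\Phi_p(z)=0$ and
\[
q:=(z,v(z)+\eps/4)\quad\text{is $(\eps/8,C_1\tau)$-thin.}
\]
Their law depends measurably on $p$.
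\end{lem}

\begin{proof}
Apply Lemma~\ref{lem:paths} to $A=\{\Phi_p<-\eps\}$ and $B=\{\Phi_p>\eps\}$. With probability at least $\frac12$ the path spends time at most $2C\tau$ in $\{|\Phi_p|\le\eps\}$. Condition on this event, which at most doubles the constants in \eqref{path}. Let $t_1$ be the first time at which $\Phi_p\circ\gamma=\eps$, and $t_0$ the last earlier time at which it vanishes. If $C_1$ is large then $|\gamma(t_1)-z|\le2C\tau\le\eps/(16\Lambda)$, and so $v(\gamma(t_1))-v(z)\ge\eps/2$. Apply Lemma~\ref{lem:steep} to $v$, with $\eps/2$ in place of $\eps$. Each choice made is a Borel function of $p$ and the path.
\end{proof}

We now arrange to iterate this lemma a fixed number $N:=4d+6$ of times. Take $C_1\ge1$ larger than the constant in Lemma~\ref{lem:steep}. Given $\eps\le\varrho$, set
\[
\eps_n:=16^{-n}\eps,\qquad\tau_n:=C_1^n\ell(\eps).
\]
Fix $\theta_0\in(0,1/(8\Lambda))$ so small that $\theta(\eps)\le\theta_0$ implies $C_1\tau_n\le\eps_n$ for all $n\le N$.

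Suppose $\theta(\eps)\le\theta_0$. Then $\ell(\eps)$ is attained by a pair of points, which by symmetry we take to lie in $\Xb$. Let $T_n$ be the Borel set of $(\eps_n,\tau_n)$-thin points of $\Xb\times\R$ for odd $n$, and of $\Yb\times\R$ for even $n$. For $1\le n\le N$:
\begin{itemize}
\item[(T1)] $T_1\ne\emptyset$, by Lemma~\ref{lem:steep};
\item[(T2)] Lemma~\ref{lem:prop} applies at each $p\in T_n$, and the ball of radius $\eps_n/(16\Lambda)$ about the resulting point $q$ lies in $T_{n+1}$;
\item[(T3)] $\int k_{\eps_n}(\Phi_p)\le\tau_n/\eps_n\le C\theta(\eps)$ for each $p\in T_n$.
\end{itemize}
In particular $\kappa\eps^{d+1}\le|T_n|\le C$ for $2\le n\le N+1$.

\section{Potentials are Lipschitz and unique}

The main step is to compare $\theta$ at two widely separated scales.

\begin{propn}\label{prop:scales}
Let $\beta:=1/(4d+4)$. Then $\theta(\delta^{1+\beta})\ge\kappa\,\theta(\delta)$ for all sufficiently small $\delta$.
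\end{propn}

\begin{proof}
Put $\eps:=\delta^{1+\beta}$. We may assume $\theta(\eps)\le\theta_0$, so that the sets $T_n$ are defined. We claim that for each $2\le n\le N$,
\begin{equation}\label{alt}
\text{either}\quad\theta(\eps)\ge\kappa\,\theta(\delta)\quad\text{or}\quad|T_n|\le C\delta^{1/2}|T_{n+1}| .
\end{equation}
This suffices. Indeed, if the second alternative held for all these $n$, then
\[
\kappa\delta^{2d+2}\le\kappa\eps^{d+1}\le|T_2|\le C\delta^{(N-1)/2}=C\delta^{2d+5/2},
\]
which is false for small $\delta$. We prove \eqref{alt} for odd $n$; the even case is its mirror image.\\

Step (1): A random point near the free boundary. Choose $p$ uniformly in $T_n$, and then $\gamma,t_0,z,q$ as in Lemma~\ref{lem:prop}. Choose $t$ uniformly in an open subinterval of $[0,L]$ which has length $\ell(\delta)$ and has $t_0$ as an endpoint. Put $w:=\gamma(t)$. By \eqref{stay},
\begin{equation}\label{w}
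|[p,\tilde w]|\le2\delta,\qquad|\tilde w-q|\le2\delta .
\end{equation}
Let $M_r$ denote the average $M_r\mu$ of Lebesgue measure $\mu$ on $T_n$. With $C_2:=2+\Lambda\sqrt{d+1}$, define
\[
D(\xi):=\delta^{-1}\big|\{p\in T_n:|[p,\xi]|\le C_2\delta\}\big|,\qquad\xi\in Y\times\R .
\]
Call $y\in Y$ {\it good} if $M_{\eps_n}(\tilde y)\ge D(\tilde y)/(64C_2)$, and {\it bad} otherwise.\\

Step (2): Suppose $w$ is good with probability at least $\frac12$. By \eqref{path} and \eqref{w}, the conditional law of $w$ given $p$ has density at most $C/\ell(\delta)$, and is carried by $\{|\Phi_p|\le2\delta\}$. So the law of $w$ has density at most $CD(\tilde y)/(\theta(\delta)|T_n|)$. Integrating over the good points and using (T3),
\[
\frac12\le\frac{C}{\theta(\delta)|T_n|}\int_YM_{\eps_n}(\tilde y)\,dy\le\frac{C\theta(\eps)}{\theta(\delta)} .
\]
This is the first alternative.\\

Step (3): Suppose $w$ is bad with probability at least $\frac12$. Partition $\R^{d+1}$ into cubes of side $\delta$. Let $\mathcal Q$ be the finite family of cubes $Q$ for which the event ``$w$ is bad and $\tilde w\in Q$'' has positive probability. For each such $Q$ fix one outcome in this event, and let $\xi_Q$ and $q_Q$ be the corresponding values of $\tilde w$ and $q$.

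If $\tilde w\in Q$, then $|[p,\xi_Q]|\le C_2\delta$ by \eqref{w}, and $\gamma$ meets the projection of $Q$ to $\R^d$. The first event has probability $\delta D(\xi_Q)/|T_n|$. Given $p$, the second has probability at most $C\delta^{d-1}$. Summing over $\mathcal Q$,
\begin{equation}\label{A}
|T_n|\le C\delta^d\sum_{Q\in\mathcal Q}D(\xi_Q).
\end{equation}

Let $|\xi-\xi_Q|\le\eps_n/(2\Lambda)$. By \eqref{tent} and the definition of a bad point,
\[
M_{\eps_n/2}(\xi)\le4M_{\eps_n}(\xi_Q)\le\frac{D(\xi_Q)}{16C_2},\qquad M_{4C_2\delta}(\xi)\ge\frac{D(\xi_Q)}{8C_2}.
\]
The balls of radius $\eps_n/(2\Lambda)$ about the points $\xi_Q$ lie in $Y\times\R$ and have bounded overlap. Lemma~\ref{lem:avg}(a) therefore gives
\begin{equation}\label{B}
\eps^{d+1}\sum_{Q\in\mathcal Q}D(\xi_Q)^2\le C\delta^3|T_n| .
\end{equation}

Finally, the balls about the points $q_Q$ provided by (T2) lie in $T_{n+1}$, and have bounded overlap by \eqref{w}. So
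\begin{equation}\label{Cc}
\eps^{d+1}\,\#\mathcal Q\le C|T_{n+1}| .
\end{equation}
Apply the Cauchy--Schwarz inequality to \eqref{A}, and insert \eqref{B} and \eqref{Cc}. The result is
\[
|T_n|\le C\delta^{2d+3}\eps^{-2d-2}|T_{n+1}|=C\delta^{1/2}|T_{n+1}|,
\]
which is the second alternative.
\end{proof}

\begin{cor}\label{cor:holder}
We have $\theta(\delta)\ge\kappa\delta^{1/8}$ for $\delta\le1$. Hence $u$ and $v$ are H\"older continuous with exponent $8/9$.
\end{cor}

\begin{proof}
Fix a small $\delta_0$ and put $\delta_{j+1}:=\delta_j^{1+\beta}$. Then $\theta(\delta_j)\ge\kappa^j\theta(\delta_0)\ge|\log\delta_j|^{-C}$ for large $j$. If $\delta_{j+1}\le\delta\le\delta_j$, then $\delta_{j+1}\ge\delta^{1+\beta}$, so $\ell(\delta)\ge\ell(\delta_{j+1})\ge\delta^{1+\beta}|\log\delta|^{-C}$. It remains to note that $\beta\le1/16$.
\end{proof}

With this bound in hand we can compare an arbitrarily small scale to a fixed one.

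\begin{thm}\label{thm:lip} (Lipschitz regularity)
Let $d\ge3$ and assume (C1)--(C2) and (H1)--(H2). Then every pair of potentials is Lipschitz on $\Xb$ and $\Yb$.
\end{thm}

\begin{proof}
Let $\eps\le\varrho$ and $\theta(\eps)\le\theta_0$. Starting from one point of $T_1$, apply Lemma~\ref{lem:prop} twice. This gives a random point $q\in T_2$ with law $\mu_2$, and then a random point of $T_3$ with law $\mu_3$. By \eqref{path}, the marginal of $\mu_2$ on $Y$ gives mass at most $Cr^{d-1}$ to balls of radius $r$. So it satisfies \eqref{energy} with $\alpha=2$.

The marginal $\sigma$ of $\mu_3$ on $X$ is the law of a point $z$ with $\Phi_q(z)=0$. Let $r\le\varrho$ be small and $x\in X$. If $z\in B_r(x)$, then $|\Phi_q(x)|\le t:=Cr^{8/9}$ by Corollary~\ref{cor:holder}, and the path containing $z$ meets $B_r(x)$. By \eqref{path} and \eqref{tent},
\[
\sigma(B_r(x))\le Cr^{d-1}\,t\,M_{2t}\mu_2(\tilde x).
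\]
Since $z$ stays at distance $\varrho$ from $\partial X$, Lemma~\ref{lem:avg}(b) gives
\[
\sigma\otimes\sigma\,\{|z-z'|\le r/2\}\le Cr^{-d}\int_X\sigma(B_r(x))^2dx\le Cr^{d-2}t^2\log^2(1/t)\le Cr^{5/2}.
\]
Thus $\sigma$ satisfies \eqref{energy} with $\alpha=5/2$ and a constant independent of $\eps$. For $\eps\le\delta\le\frac14$ we now use, in turn, (T3), Lemma~\ref{lem:avg}(b), and \eqref{lower} together with Corollary~\ref{cor:holder}:
\[
C\theta(\eps)\ge\int_YM_{\eps_3}\mu_3(\tilde y)\,dy\ge\int_YM_{4\delta}\mu_3(\tilde y)\,dy-C\delta^{1/4}\ge\kappa\delta^{1/8}-C\delta^{1/4}.
\]
Fix $\delta$ so that the right side is positive. Then $\theta(\eps)$ is bounded below for all small $\eps$.
\end{proof}

\begin{thm}\label{thm:unique} (Uniqueness)
Under the same hypotheses, any two pairs of potentials $(u,v)$ and $(u',v')$ satisfy $u'-u=v-v'=\text{constant}$.
\end{thm}

\begin{proof}
Both pairs are Lipschitz. Let $\Phi':=c+u'+v'$. By \eqref{slack} the open set $\{\Phi\Phi'<0\}$ is null, hence empty. So for each $x\in X$ the relatively closed sets
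\[
A:=\{\Phi(x,\cdot)\le0,\ \Phi'(x,\cdot)\le0\},\qquad B:=\{\Phi(x,\cdot)\ge0,\ \Phi'(x,\cdot)\ge0\}
\]
cover $Y$. For almost every $x$ they contain $\{h(x,\cdot)>0\}$ and $\{h(x,\cdot)<\hb(x,\cdot)\}$ up to null sets, and so have positive measure by (H1)--(H2). Then $\Hs^{d-1}(A\cap B)>0$ by Lemma~\ref{lem:sep}.

Suppose $u$ and $u'$ have different gradients at such an $x$. For $y\in A\cap B$ both $\Phi$ and $\Phi'$ vanish at $(x,y)$. Since $\Phi\Phi'\ge0$, the vectors $\nabla_x\Phi$ and $\nabla_x\Phi'$ are linearly dependent there. This means that $-\nabla_xc(x,y)$ lies on the line through $\nabla u(x)$ and $\nabla u'(x)$. By (C2), $A\cap B$ is then contained in countably many smooth curves, which is impossible as $d-1\ge2$.

Hence $u'-u$ is constant, and likewise $v'-v$. The two constants sum to zero because $\Phi$ and $\Phi'$ have a common zero.
\end{proof}

\section{Potentials are differentiable outside a small set}

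In this section the data are smooth. We say $u$ is {\it of class $C^s$ at $x_0$} if it differs from a polynomial by $O(|x-x_0|^s)$. To study this property we first expand $F^\pm$. For $x\in X$, let $e(x)\in[0,\infty]$ be the supremum of those $s\ge0$ for which some polynomial $P$ on $\R^{d+1}$ satisfies
\[
F^\pm(p)=P(p)+O(|p-\tilde x|^s)\qquad\text{as }p\to\tilde x,
\]
for both signs. Define $e(y)$ for $y\in Y$ symmetrically.

\begin{propn}\label{prop:count}
For each $s>0$ there are sets $N_k\subset X$ with $\#N_k\le Ck4^{ks}$, such that every $x$ with $e(x)<s$ lies within $3\cdot2^{-k}$ of $N_k$ for infinitely many $k$. In particular $\dim\{e<s\}\le2s$.
\end{propn}

\begin{proof}
Step (1): Decomposition in frequency. Let $\phi$ be an even Schwartz function on $\R$ whose Fourier transform equals $1$ on $[-1,1]$ and vanishes outside $[-2,2]$. Put $H(t):=\int_t^\infty\phi$, and for $p=(x,a)\in X^+\times\R$ define the smooth functions
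\[
F_j(p):=\int_YH(2^j\Phi_p(y))\,\hb(x,y)\,dy,\qquad\Delta_j:=F_j-F_{j-1}.
\]
Since $H-1_{(-\infty,0)}$ is integrable,
\begin{equation}\label{L1}
\int_\R|F_j(x,a)-F^-(x,a)|\,da\le C2^{-j}\qquad\text{for }x\in X .
\end{equation}

The function $\psi(t):=H(t)-H(t/2)$ is Schwartz, with Fourier transform supported in $\frac12\le|\lambda|\le2$. For each multi-index $\alpha$, the function $2^{-j|\alpha|}D^\alpha\Delta_j$ is a combination, with bounded coefficients, of finitely many terms $\int_Y\psi^{(l)}(2^j\Phi_p)A(x,y)\,dy$, where $A$ is smooth and independent of $j$. The Fourier transform in $a$ of such a term is
\[
2^{-j}\,\widehat{\psi^{(l)}}(2^{-j}\lambda)\int_Ye^{i\lambda c(x,y)}A(x,y)e^{i\lambda v(y)}dy .
\]
By Plancherel's theorem and the mirror image of Lemma~\ref{lem:osc},
\[
\|2^{-j|\alpha|}D^\alpha\Delta_j\|^2_{L^2(X^+\times\R)}\le C_\alpha2^{-j(d+1)} .
\]
Let $n$ be the integer with $n<s\le n+1$, and put
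\[
b_j(p):=\max_{|\alpha|\le n+1}2^{-j|\alpha|}|D^\alpha\Delta_j(p)| .
\]
Sobolev's inequality on balls of radius $2^{-j-1}$ shows that
\begin{equation}\label{sieve}
\sum_ib_j(p_i)^2\le C
\end{equation}
whenever the balls of this radius about the points $p_i$ are disjoint and lie in $X^+\times\R$.\\

Step (2): Counting. Fix an integer $K\ge2s+1$. For large $k$, call $x\in X$ {\it $k$-bad} if $b_j(p)>2^{-ks}$ for some $k\le j\le Kk$ and some $p$ with $|p-\tilde x|\le2^{-k}$. Let $N_k$ be a maximal $3\cdot2^{-k}$-separated set of $k$-bad points. The points $p$ belonging to different elements of $N_k$ are $2^{-k}$-separated. By \eqref{sieve}, each $j$ accounts for at most $C4^{ks}$ elements, so $\#N_k\le Ck4^{ks}$.\\

Step (3): Suppose $x_0$ is not $k$-bad for any $k\ge k_0$. We show $e(x_0)\ge s$, which will complete the proof. For $j\ge k_0$ and $|\alpha|\le n+1$ we have $|D^\alpha\Delta_j|\le2^{j(|\alpha|-s)}$ on the ball of radius $2^{-j}$ about $\tilde x_0$. So the Taylor polynomials of degree $n$ at $\tilde x_0$ of $F_{k_0}$ and of the $\Delta_j$, $j>k_0$, sum to a polynomial $P$. Let $R=2^{-k}$ with $k$ large, and $|p-\tilde x_0|\le R$. We use Taylor's theorem for $j\le k$, and estimate $\Delta_j$ and its Taylor polynomial separately for $j>k$:
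\begin{align*}
|F_{Kk}(p)-P(p)|&\le C\sum_{j\le k}R^{n+1}2^{j(n+1-s)}+\sum_{k<j\le Kk}R^s+C\sum_{j>k}\sum_{l=0}^nR^l2^{j(l-s)}\\
&\le CkR^s ,
\end{align*}
where the first sum runs over $k_0\le j\le k$.

To return to $F^\pm$, observe that for $t>0$,
\[
F^-(x,a+t)\le F^-(x,a)\le F^+(x,a)\le F^-(x,a-t).
\]
Average over $0<t<R^{s+1}$. By \eqref{L1}, replacing $F^-$ by $F_{Kk}$ in the two outer averages costs at most $C2^{-Kk}R^{-s-1}\le CR^s$. Since $P$ is locally Lipschitz, we obtain $|F^\pm(p)-P(p)|\le CkR^s$ for $|p-\tilde x_0|\le R/2$. Hence $e(x_0)\ge s$.
\end{proof}

\begin{lem}\label{lem:implicit}
Let $s=0$ or $0<s<e(x_0)$. Then there is a constant $C(x_0)$ such that
\begin{equation}\label{slab}
|\{|\Phi(x_0,\cdot)|\le r\}|\le C(x_0)\,r^{\min(s,1)}\qquad\text{for all }r>0 .
\end{equation}
If $s>1$, then $u$ is of class $C^s$ at $x_0$.
\end{lem}

\begin{proof}
The case $s=0$ is trivial. Otherwise let $a_0:=u(x_0)$, and let $P$ be as in the definition of $e$. Then
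\begin{align*}
\int_{\{|\Phi(x_0,\cdot)|\le r\}}\hb(x_0,y)\,dy&=F^+(x_0,a_0-r)-F^-(x_0,a_0+r)\\
&=-2r\,\partial_aP(\tilde x_0)+O(r^2+r^s),
\end{align*}
which gives \eqref{slab}. By \eqref{lower} and Theorem~\ref{thm:lip}, the left side is at least $\kappa r$ for small $r$. So $\partial_aP(\tilde x_0)<0$ if $s>1$.

Since $\tilde x\in G_X$ and $u$ is Lipschitz, $P(x,u(x))=f(x)+O(|x-x_0|^s)$. The implicit function theorem gives a smooth $u_0$ near $x_0$ with $u_0(x_0)=a_0$ and $P(x,u_0(x))=f(x)$. Subtracting the two equations yields $u-u_0=O(|x-x_0|^s)$.
\end{proof}

Combining the last two results, we have:

\begin{thm}\label{thm:taylor} (Differentiability)
Let $d\ge3$, assume (C1)--(C2) and (H1)--(H2), and let the data be smooth. For each $s>1$, the points at which $u$ is not of class $C^s$ form a set of dimension at most $2s$. Outside a set of dimension at most $2$, the potential $u$ is of class $C^s$ for some $s>1$, and in particular is differentiable. The same holds for $v$.
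\end{thm}

\begin{proof}
By Lemma~\ref{lem:implicit} the exceptional sets lie in $\{e\le s\}$ and $\{e\le1\}$. Apply Proposition~\ref{prop:count} with exponents decreasing to $s$ and to $1$.
\end{proof}

\section{The free boundary is regular outside a small set}

Let $W:=\{\Phi<0\}$ and $Z:=\{\Phi=0\}$, both taken in $X\times Y$. Then $W$ is open, and the {\it free boundary} $\partial W\cap(X\times Y)$ is contained in $Z$.

\begin{defn}
A point $z_0\in Z$ is regular of order $s>1$ if there is a smooth function $\Psi$ with $\nabla\Psi(z_0)\ne0$ and $\Phi(z)=\Psi(z)+O(|z-z_0|^s)$.
\end{defn}

In a small ball $B_r(z_0)$ about such a point, $W$ coincides with one side of the smooth hypersurface $\{\Psi=0\}$ outside a layer of width $O(r^s)$. So $z_0$ belongs to the free boundary, which has a tangent hyperplane there. If $s>2$ it also has a second fundamental form.

\begin{thm}\label{thm:fb} (Regularity of the free boundary)
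Let $d\ge3$ and assume (C1)--(C2) and (H1)--(H2).
\begin{enumerate}[(a)]
\item We have $\Hs^{2d-1}(Z)<\infty$, and $h=\hb1_W$ almost everywhere.
\end{enumerate}
If the data are smooth, then moreover:
\begin{enumerate}[(a)]
\setcounter{enumi}{1}
\item The points of $Z$ at which $\Phi$ is not differentiable form a set of dimension at most $d+1$.
\item There is $\Sigma\subset Z$ with $\dim\Sigma\le d+1+2/d$ such that every point of $Z\setminus\Sigma$ is regular of some order, and $Z\setminus\Sigma$ is contained in countably many $C^1$ hypersurfaces.
\item For each $s>1$, the points of $Z\setminus\Sigma$ which are not regular of order $s$ form a set of dimension at most $d-1+2s$. In particular, $\Hs^{2d-1}$-almost every point of $Z$ is regular of every order $s<d/2$.
\end{enumerate}
\end{thm}

\begin{proof}[Proof of (a)]
Apply Lemma~\ref{lem:avg}(b), with $\alpha=5/2$, to the law of $\tilde x$ for $x$ uniform in $X$. With \eqref{tent} this gives $|\{|\Phi|\le\eps\}|\le C\eps$. So $Z$ is null, and $h=\hb1_W$ by \eqref{slack}. Let $Z'\subset Z$ be compact and $r$ small. By Theorem~\ref{thm:lip}, balls of radius $r$ centred in $Z'$ lie in $\{|\Phi|\le Cr\}$, so at most $Cr^{1-2d}$ of them can be disjoint. Hence $\Hs^{2d-1}(Z')\le C$, with $C$ independent of $Z'$.
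\end{proof}

\begin{proof}[Proof of (b)--(d)]
We use the following covering principle. Let $S\subset\{e<s_2\}$ and $E\subset S\times Y$. Suppose that for all small $R$ and all $x_0\in S$, the part of $E$ over $\{|x-x_0|\le6R\}$ can be covered by $CR^{-b}$ balls of radius $R$. Then
\begin{equation}\label{cover}
\dim E\le2s_2+b .
\end{equation}
Indeed, for any large $k_0$, Proposition~\ref{prop:count} covers $E$ using $Ck2^{k(2s_2+b)}$ balls of radius $2^{-k}$ for each $k\ge k_0$.\\

Step (1): We show that for $s\ge1$,
\begin{equation}\label{rough}
\dim\{(x,y)\in Z:e(x)\le s\}\le d-1+2s .
\end{equation}
Consider the set $\{s_1<e<s_2\}$ with $s_1>0$, or the set $\{e<s_2\}$ with $s_1:=0$. It is a countable union of sets $S$ on which \eqref{slab} holds with exponent $\min(s_1,1)$ and a uniform constant. Fix one of them and a compact set $Y'\subset Y$, and let $E:=Z\cap(S\times Y')$.

If $x_0\in S$, $(x,y)\in E$ and $|x-x_0|\le6R$, then $B_R(y)\subset\{|\Phi(x_0,\cdot)|\le CR\}$ by Theorem~\ref{thm:lip}. By \eqref{slab}, an $R$-separated set of such points $y$ has at most $CR^{\min(s_1,1)-d}$ elements. So \eqref{cover} applies with $b=d-\min(s_1,1)$. Covering $[0,s]$ by arbitrarily short intervals bounds the dimension in \eqref{rough} by
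\[
\max_{0\le t\le s}\,\big(2t+d-\min(t,1)\big)=d-1+2s .
\]

Step (2): We show that the critical set
\[
Z_0:=\{(x,y)\in Z:e(x)>1,\ \nabla_x\Phi(x,y)=0\}
\]
has dimension at most $d+1+2/d$. Let $1<s_1<2$. By Lemma~\ref{lem:implicit}, $\{e>s_1\}$ is a countable union of sets $S$, each at positive distance from $\partial X$, such that
\begin{equation}\label{jet}
|u(x')-u(x)-\nabla u(x)\cdot(x'-x)|\le C_S|x'-x|^{s_1}\qquad\text{for }x\in S,\ x'\in X .
\end{equation}
Let $x_0,x\in S$ with $|x-x_0|\le6R$ and $R$ small. Comparing the two expansions on $B_R(x_0)$ gives $|\nabla u(x)-\nabla u(x_0)|\le CR^{s_1-1}$. So $(x,y)\in Z_0$ implies
\[
|\nabla_xc(x_0,y)+\nabla u(x_0)|\le CR^{s_1-1}.
\]
By the mirror image of \eqref{loc}, this confines $y$ to boundedly many balls of radius $CR^{s_1-1}$. Hence the part of $Z_0$ over $S\cap\{|x-x_0|\le6R\}$ is covered by $CR^{-d(2-s_1)}$ balls of radius $R$.

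Covering $S$ by $CR^{-d}$ balls and letting $s_1\uparrow2$, we see that the part of $Z_0$ over $\{e\ge2\}$ has dimension at most $d$. By \eqref{cover} and short intervals, the part over $\{1+1/d\le e<2\}$ has dimension at most
\[
\max_{1+1/d\le t\le2}\big(2t+d(2-t)\big)=d+1+2/d .
\]
The remaining part obeys the same bound, by \eqref{rough} with $s=1+1/d$.\\

Step (3): Conclusion. Let $\Sigma_1$ be the set of $(x,y)\in Z$ with $e(x)\le1$ or $e(y)\le1$. By \eqref{rough} and its mirror image, $\dim\Sigma_1\le d+1$. Together with Lemma~\ref{lem:implicit} this proves (b).

Put $\Sigma:=\Sigma_1\cup Z_0$. At a point $(x,y)\in Z\setminus\Sigma$ we have $\nabla\Phi\ne0$, so by Lemma~\ref{lem:implicit} the point is regular of every order $1<s<\min(e(x),e(y))$. Now \eqref{rough} gives (d); note that $d+1+2/d<2d-1$.

Finally, \eqref{jet} and the H\"older bound for $\nabla u$ on $S$ are the hypotheses of Whitney's extension theorem \cite[Chapter VI]{S}. So $u$ and $\nabla u$ agree on $S$ with a $C^1$ function and its gradient. The same is true of $v$ on the corresponding sets $S'\subset Y$. Thus $(Z\setminus\Sigma)\cap(S\times S')$ lies in the non-critical part of the zero set of a $C^1$ function. Countably many such products cover $Z\setminus\Sigma$, which proves (c).
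\end{proof}

\section{Appendix: Examples}

In each example we choose $u$ and $v$, put $W:=\{\Phi<0\}$, and let $f$ and $g$ be the marginals of $h:=\hb1_W$. Then $h$ is optimal, since any competitor $h'$ satisfies $\int c(h'-h)=\int\Phi(h'-h)\ge0$. What must be checked is the regularity of the marginals, and (H2).\\

\noindent{\bf Example~\ref{ex:cone}.} Here $f=|\{y\in Y:y_1>\frac12\}|$ is constant. The value $g(y)$ is the volume of the spherical sector $\{x\in X:x_1>|x|/(2|y|)\}$, which is positive and real analytic for $|y|>\frac12$. The density $g(y)/|X|\le\frac12$ has marginals $f$ and $g$, so (H2) holds. By Theorem~\ref{thm:unique}, no choice of potentials is differentiable at the origin.\\

\noindent{\bf Example~\ref{ex:crease}.} Write $r=|x|$ and $\rho=|y|$. In $\R^3$ take
\[
X=\{10<r<12\},\qquad Y=\{10<\rho<13\},\qquad\hb=\frac1{2\pi r\rho}.
\]
Choose smooth functions $R$ and $w$ on $[10,13]$ as follows. Let $R=11$ on $[10,11]$, $R'<0$ on $(11,12)$, and $R=10$ on $[12,13]$. Let $w=0$ on $[10,12]$ and $0<w\le1$ on $(12,13]$. Define $\zeta(r)\in(11,12)$ by $R(\zeta(r))=r$ for $10<r<11$, and set $\zeta(r):=10$ for $r>11$. The function
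\[
U(\rho):=\frac{13+\rho}2-\frac{10}{13-\rho}
\]
decreases on $[10,12]$, with values between $2$ and $9$. Define radial potentials by
\[
u'(r):=U(\zeta(r)),\qquad v(\rho):=\rho R(\rho)-u(R(\rho))-w(\rho).
\]
Then $u'$ jumps from $U(11)$ to $U(10)$ at $r=11$. On the other hand $v$ is smooth, because $v'=R+(\rho-U)R'-w'$, where the middle term vanishes outside $[11,12]$.

The function
\[
\Psi(r,\rho):=r\rho-u(r)-v(\rho)=w(\rho)+\int_{R(\rho)}^r(\rho-u'(t))\,dt
\]
is positive exactly when $r>R(\rho)$, and is less than $r\rho$. For fixed $x$ and $\rho$, the directions $y/\rho$ with $(x,y)\in W$ form a spherical cap of area $2\pi\Psi_+/(r\rho)$. Therefore
\[
r^2f=\int_{10}^{13}\Psi_+\,d\rho,\qquad\rho^2g=\int_{10}^{12}\Psi_+\,dr .
\]
Both are positive on the closed intervals, and
\[
(r^2f)'=\int_{\zeta(r)}^{13}(\rho-u'(r))\,d\rho=10,\qquad(\rho^2g)'=\int_{R(\rho)}^{12}(r-v'(\rho))\,dr .
\]
So the data are smooth. Averaging $h$ over rotations of $y$ gives the density $\hb\Psi_+/(2r\rho)\le\hb/2$, which has the same marginals. Thus (H2) holds.

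For $r=11$ and $11<\rho<13$, each cap is bounded by a circle. These circles sweep out a four-dimensional subset of $\partial W$. Along it $\nabla_y\Phi$ is continuous and non-zero while $\nabla_x\Phi$ jumps, so $\partial W$ has a crease.\\

\noindent{\bf Example~\ref{ex:plane}.} Fix a small $\eps>0$. Write $x=re^{i\varphi}$ and $y=\rho e^{i\vartheta}$, and take
\[
X=Y=\{re^{i\varphi}:1<r<2,\ |\varphi|<\pi-\eps\},\qquad\hb=1,\qquad c=-r\rho\sin(\varphi-\vartheta).
\]
This cost becomes $-x\cdot y$ after $Y$ is rotated through a right angle. Let $\chi$ be any non-decreasing function with $\chi(\varphi)=\pm1$ for $\pm\varphi\ge\eps$. Put $u=-\eps\chi(\varphi)$ and $v=\eps\chi(\vartheta)$, so that
\[
-\Phi=r\rho\sin(\varphi-\vartheta)+\eps\big(\chi(\varphi)-\chi(\vartheta)\big).
\]
If $|\varphi-\vartheta|<\pi$, this has the sign of $\varphi-\vartheta$. If $|\varphi-\vartheta|\ge\pi$, the two angles have opposite signs and exceed $\eps$ in size, so the last term equals $\pm2\eps$. Hence $W$ does not depend on $\chi$.

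To examine the marginals, take $\chi$ continuous. At any zero of $\Phi$ we have $c\in\{0,\pm2\eps\}$. Join $x$ to $x'$ by a path in $X$ of length at most $C|x-x'|$. If exactly one of $(x,y)$ and $(x',y)$ lies in $W$, then $\Phi(\cdot,y)$ vanishes somewhere on this path, so $y$ lies in one of three strips of width $C|x-x'|$. Thus $f$ is Lipschitz, and similarly $g$. As $\eps\to0$, both marginals converge uniformly to half the area of the annulus. For small $\eps$ they are therefore positive, and the feasible density $f(x)g(y)/\int f$ is uniformly close to $\frac12$. This gives (H1)--(H2).

Every $\chi$, continuous or not, yields a pair of potentials for these data. So Theorems~\ref{thm:lip} and~\ref{thm:unique} both fail when $d=2$.

\end{document}
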